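\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fp}{{\mathfrak p}}
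\newcommand{\e}{{\mathrm e}}
\newenvironment{inputlist}
  {\begin{enumerate}\renewcommand{\labelenumi}{\textup{(I$_{\arabic{enumi}}$)}}}
  {\end{enumerate}}
\newenvironment{outputlist}
  {\begin{enumerate}\renewcommand{\labelenumi}{\textup{(O$_{\arabic{enumi}}$)}}}
  {\end{enumerate}}

\title[Shortest formulas for intermediate sums]{Intermediate Sums on Polyhedra:
Shortest Formulas and Optimal Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Baldoni, Berline, K\"oppe and Vergne computed the generating function and the
Ehrhart quasi-polynomial of an intermediate sum in polynomial time, when the
slicing subspace has fixed codimension~$k$. The exponent, inherited from
Barvinok's decomposition, is of order $k\log k$. For every simplicial cone and
every slicing subspace, we determine the length of a shortest formula for the
generating function, up to a factor depending only on~$k$. We compute such a
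formula in polynomial time per term. In the worst case the length has order
$d^k(\log D)^{k-1}$, where $d$ is the dimension and $D$ the largest index of a
projected face. In particular, Barvinok's bound $(\log D)^{O(k\log k)}$ is
replaced by the sharp bound $(\log D)^{k-1}$. As a result, the exponent for
computing intermediate Ehrhart quasi-polynomials, and for counting lattice
points in dimension~$k$, drops to $O(k)$. This is optimal under the Exponential
Time Hypothesis, and counting lattice points in a simplex is $\#$W[1]-hard with
the dimension as parameter.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Consider a rational polytope $\fp\subset V=\R^d$, a polynomial $h$, and a
rational subspace $L\subset V$ of codimension~$k$. The \emph{intermediate sum},
which goes back to Barvinok~\cite{Bar06}, is
\[
S^L(\fp,h)=\sum_{x}\int_{\fp\cap(x+L)}h(y)\,\mathrm dy,
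\]
where $x$ ranges over the image of $\Z^d$ in $V/L$. For $L=\{0\}$ and $h=1$ it
counts the lattice points of~$\fp$. With $\e^{\la\xi,y\ra}$ in place of $h$, one
obtains the \emph{generating function} $S^L(\fp)(\xi)$, which is defined for
cones as well.

Baldoni, Berline, K\"oppe and Vergne~\cite{BBKV} gave two algorithms which run in
polynomial time for fixed~$k$. The first computes a short formula for
$S^L(s+\fc)(\xi)$, where $\fc$ is a simplicial cone and the vertex $s$ is
symbolic. The second computes the real Ehrhart quasi-polynomial
$t\mapsto S^L(t\fp,\la\ell,x\ra^M)$ of a simple polytope. Both rely on
Barvinok's signed decomposition~\cite{Bar94,BP} of a $k$-dimensional cone of
index $D$ into unimodular cones. One step of that recursion produces up to $k$
cones of index at most $D^{1-1/k}$, so the number of cones is bounded in terms of
\[
(\log D)^{\kappa},\qquad \kappa=\frac{\log k}{\log (k/(k-1))}\sim k\ln k .
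\]
As far as we know, this is still the state of the art. Recursions of the same
kind are used for modular symbols and Dedekind sums~\cite{AR,GS}. The recent
method of Xin and Zhang~\cite{XZ} is also a recursion of doubly logarithmic
depth, with an unspecified exponent. For counting lattice points in
dimension~$k$, with input length $|I|$, the time $|I|^{O(k\log k)}$ is quoted as
the best known general bound in~\cite{DDHSW}. By contrast, the existence of a
lattice point is decided in time $f(k)|I|^{O(1)}$~\cite{Len}.

\medbreak
We attach to the pair $(\fc,L)$ an integer $\omega(\fc,L)$, defined by counting
certain boxes, and prove the following. Constants depend only on~$k$.
\begin{enumerate}[1.]
\item For \emph{every} simplicial cone, a shortest formula for $S^L(s+\fc)$ has
$\omega(\fc,L)$ terms, up to a constant factor. Such a formula can be computed
in time $\omega(\fc,L)\,|I|^{O(1)}$, up to a constant factor, with an absolute
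exponent (Theorems~\ref{th:short} and~\ref{th:lower}).
\item The worst-case length has exact order $d^k(\log D)^{k-1}$, where $D$ is the
largest index of a projected $k$-face (Corollary~\ref{cor:worst}). For
$L=\{0\}$, the right exponent in Barvinok's theorem is therefore $k-1$.
\item The intermediate Ehrhart quasi-polynomial of a simple polytope, and the
number of lattice points of any polytope in $\R^k$, can be computed in time
$f(k)|I|^{O(k)}$ (Theorem~\ref{th:ehrhart} and Corollary~\ref{cor:count}).
\item Under the Exponential Time Hypothesis, the exponent $O(k)$ cannot be
replaced by $o(k)$, even for counting lattice points in a simplex. That problem
is $\#$W[1]-hard with parameter~$k$ (Theorem~\ref{th:hard}).
\end{enumerate}

The decomposition behind these results is not recursive. Minkowski's theorem
provides a dual lattice vector in each dyadic box of volume slightly larger than
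$2^kD$. The boxes are indexed by the lattice points of a simplex, and the vectors
label these points as in Sperner's lemma. A degree argument turns the labelling
into a signed decomposition into cones of bounded index. For the lower bound, we
expand an arbitrary formula in a random direction and show that one term can
account for only boundedly many of the relevant boxes. The same estimate tells
the algorithm where to look for these boxes.

Several ingredients have earlier sources. The reduction from $(\fc,L)$ to
$k$-dimensional cones is that of~\cite{BV,BBKV}, and the passage to Ehrhart
quasi-polynomials follows~\cite{BBDKV,BBKV}. For $k=2$, the upper bound is the
classical one from continued fractions. Boxes of varying shape underlie the
continued fractions of Minkowski and Voronoi (see~\cite{KU}) and Skriganov's
estimates for lattice point errors~\cite{Skr}. A dyadic subdivision also gives
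the exponent $k-1$ for the number of vertices of an integer hull~\cite{CHKM},
where it is sharp~\cite{BHL}. McMullen~\cite{McM} used a topological argument on
the same family of norms to find well-rounded lattices. In the hardness proof we
store data in a continued fraction, an idea we take from Nguyen and
Pak~\cite{NP}.

Our unconditional lower bound concerns generating functions of cones, written
with at most $k$ binomials in each denominator, as in~\cite{Bar94,BBKV}. For
numerical values and Ehrhart quasi-polynomials the lower bound is conditional,
and it determines the exponent only up to a constant factor.

\section{Notations and basic facts}

\subsection{Conventions}
We write $\Lambda=\Z^d$ and assume $k\ge1$. The letters $C$ and $c$ denote
positive computable constants which depend only on~$k$ and may change from line
to line. The constants in $O(\cdot)$ are absolute. The length of the input of an
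algorithm is~$|I|$. The fractional part of $t$ is $\{t\}$.

The cone generated by $w_1,\dots,w_m$ is $\fc(w_1,\dots,w_m)$. Simplicial cones
are full-dimensional in the space under consideration. The \emph{index} of a
rational simplicial cone is the index of the sublattice spanned by its primitive
generators; the cone is \emph{unimodular} if the index is~$1$. We write $[\fp]$
for the indicator function of $\fp$, and $\CL(V)$ for the span of the indicator
functions of polyhedra containing lines. Lebesgue measure on a rational subspace
is normalized by its lattice.

\subsection{Valuations and generating functions}
We use the following facts from \cite[Section~2]{BBKV} and~\cite{BP}. They hold
for polyhedra whose defining hyperplanes have rational directions.

The map $\fp\mapsto S^L(\fp)$, with values in meromorphic functions of
$\xi\in V^*$, respects linear relations between indicator functions and vanishes
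on polyhedra containing lines. For $L=\{0\}$ and a lattice $G$ it is denoted by
$S(\fp,G)$. For $L=V$ it is the integral of $\e^{\la\xi,y\ra}$. If $\fp$ is a
polytope with vertex set $\CV$ and cones of feasible directions $\fc_s$, Brion's
theorem gives
\begin{equation}\label{eq:brion}
S^L(t\fp)=\sum_{s\in\CV}S^L(ts+\fc_s)\qquad\text{for all real }t>0.
\end{equation}
If $u_1,\dots,u_k$ is a basis of a lattice $G$, with dual basis
$\eta_1,\dots,\eta_k$, then
\begin{equation}\label{eq:unimodular}
S(s+\fc(u_1,\dots,u_k),G)(\xi)=\e^{\la\xi,s\ra}\prod_{i=1}^k
\frac{\e^{\{-\la\eta_i,s\ra\}\la\xi,u_i\ra}}{1-\e^{\la\xi,u_i\ra}}.
\end{equation}
Finally, a linear relation between indicator functions of closed cones also
holds for the dual cones \cite[Corollary~2.8]{BP}. A relation between rational
cones which holds outside finitely many rational hyperplanes holds modulo
lower-dimensional rational cones, so the dual relation holds modulo $\CL(V)$.

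\subsection{The Brion--Vergne decomposition}\label{sub:BV}
Let $\fc=\fc(w_1,\dots,w_d)$ be a rational simplicial cone, and let $\bar w_j$ be
the image of $w_j$ in $V/L$. Let $\CB$ be the set of
$\sigma\subseteq\{1,\dots,d\}$ such that $(\bar w_j)_{j\in\sigma}$ is a basis of
$V/L$. For $\sigma\in\CB$ put
\[
V_\sigma=\operatorname{span}(w_j:j\in\sigma),\qquad
\Lambda_\sigma=V_\sigma\cap(\Lambda+L),
\]
and let $\rho_\sigma\colon V\to L$ be the projection along $V_\sigma$. The
quotient map identifies $\Lambda_\sigma$ with the image of $\Lambda$ in $V/L$.

\begin{theorem}[{\cite[Theorem 1.2]{BV}, as stated in \cite[Section 3.2]{BBKV}}]
\label{th:BV}
Let $a$ be a point of the projection of $\fc$ on $V/L$ whose coordinates in each
basis $(\bar w_j)_{j\in\sigma}$ are nonzero, with signs $\epsilon_{\sigma,j}$.
Put $\epsilon(\sigma)=\prod_{j\in\sigma}\epsilon_{\sigma,j}$,
$\fa_\sigma=\fc(\epsilon_{\sigma,j}w_j:j\in\sigma)$ and
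$\fb_\sigma=\fc(\rho_\sigma(w_j):j\notin\sigma)$. Then
\[
[\fc]\equiv\sum_{\sigma\in\CB}\epsilon(\sigma)\,[\fa_\sigma+\fb_\sigma]
\mod\CL(V).
\]
\end{theorem}

We take $a=\sum_j\varepsilon^j\bar w_j$ with $\varepsilon>0$ small. Then
$\epsilon_{\sigma,j}$ is the sign of the first nonzero number among the $j$-th
coordinates of $\bar w_1,\dots,\bar w_d$ in the basis $\sigma$.

The generating function of $s+\fa_\sigma+\fb_\sigma$ is a sum over $V_\sigma$
times an integral over~$L$. Hence, for every $s\in V$,
\begin{equation}\label{eq:BV}
S^L(s+\fc)(\xi)=\sum_{\sigma\in\CB}R_\sigma(\xi)\,
\e^{\la\xi,\rho_\sigma(s)\ra}\,
S\bigl(s-\rho_\sigma(s)+\fa_\sigma,\Lambda_\sigma\bigr)(\xi).
\end{equation}
Here
$R_\sigma(\xi)=(-1)^{d-k}\epsilon(\sigma)\operatorname{vol}_\sigma/
\prod_{j\notin\sigma}\la\xi,\rho_\sigma(w_j)\ra$, and
$\operatorname{vol}_\sigma>0$ is the volume of the parallelepiped spanned in $L$
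by the $\rho_\sigma(w_j)$, $j\notin\sigma$.

\section{Unimodular decomposition of a simplicial cone}\label{sec:cone}

\subsection{Dyadic boxes}
In this section, $U$ is a space of dimension $k$ with a lattice~$G$, and
$\fa\subset U$ is a rational simplicial cone of index~$D$. We use the primitive
generators of $\fa$ as a basis of $U$, and the dual basis in $U^*$. Then $\fa$
and its dual are the orthant $\R^k_{\ge0}$, the lattice $G\supseteq\Z^k$ has
determinant $1/D$, and $G^*\subseteq\Z^k$ has determinant~$D$. Let $N$ be the
integer with
\[
D<2^N\le2D,
\]
and let $\CT=\{\nu\in\Z_{\ge0}^k:\nu_1+\dots+\nu_k=N\}$. For $\nu\in\CT$,
$y\in U^*$ and $x\in U$ put
\[
\|y\|_\nu=\max_j2^{-\nu_j}|y_j|,\qquad |x|_\nu=\max_j2^{\nu_j}|x_j|.
\]
The norm $\|\cdot\|$ without subscript is the maximum norm.

\begin{definition}
Let $\lambda(\nu)$ be the least $\lambda$ such that $G^*$ contains $k$ linearly
independent vectors with $\|y\|_\nu\le\lambda$. The point $\nu\in\CT$ is
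\emph{full} if $\lambda(\nu)\le2$. We denote by $\CF$ the set of full points, and
put $\omega(\fa)=|\CF|$.
\end{definition}

The number $\omega(\fa)$ is unchanged if the generators are permuted or their
signs are changed. Clearly
\begin{equation}\label{eq:trivial}
\omega(\fa)\le\binom{N+k-1}{k-1},\qquad
\lambda(\nu')\le2^{\|\nu-\nu'\|}\lambda(\nu).
\end{equation}
A nonzero $x\in G$ pairs to a nonzero integer with one of any $k$ independent
vectors of $G^*$. Since $|\la y,x\ra|\le k\|y\|_\nu|x|_\nu$, it follows that
\begin{equation}\label{eq:transfer}
|x|_\nu\ge\frac1{k\lambda(\nu)}\qquad\text{for }x\in G\setminus\{0\}.
\end{equation}

\subsection{Cone decomposition from a labelling}

\begin{proposition}\label{prop:decomp}
There is a finite family of bases $(u^\gamma_1,\dots,u^\gamma_k)$ of $G$, with
signs $\epsilon_\gamma=\pm1$ and points $\nu^\gamma\in\CF$, for
$\gamma\in\Gamma$, such that
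\begin{equation}\label{eq:decomp}
[\fa]\equiv\sum_{\gamma\in\Gamma}\epsilon_\gamma\,
[\fc(u_1^\gamma,\dots,u_k^\gamma)]\mod\CL(U).
\end{equation}
Each point of $\CF$ occurs at most $C$ times among the $\nu^\gamma$, and
$|u_i^\gamma|_{\nu^\gamma}\le C$. In particular, $|\Gamma|\le C\omega(\fa)$.
\end{proposition}

\begin{proof}
For $k=1$ we have $D=\omega(\fa)=1$ and one term suffices. Let $k\ge2$.

\emph{Labels.} The open box $\|y\|_\nu<1$ has volume $2^{k+N}>2^kD$. By
Minkowski's theorem it contains a nonzero vector $y(\nu)\in G^*$. We choose one
whose first nonzero coordinate is positive, and call it the label of~$\nu$. Its
coordinates are integers, so
\begin{equation}\label{eq:sperner}
\nu_j=0\quad\Longrightarrow\quad y(\nu)_j=0.
\end{equation}

\emph{Cells.} In the coordinates $z_j=\nu_1+\dots+\nu_j$, the convex hull
$\Delta$ of $\CT$ is the simplex $0\le z_1\le\dots\le z_{k-1}\le N$. The
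hyperplanes $z_i\in\Z$ and $z_i-z_j\in\Z$ cut it into simplices with vertices in
$\CT$, which we call cells. This is the Freudenthal--Kuhn triangulation. Each
point of $\CT$ lies in at most $k!$ cells, and two vertices of one cell satisfy
$\|\nu-\nu'\|\le1$.

Order the vertices $\nu^1,\dots,\nu^k$ of each cell $\pi$ so that
$\det(\nu^1,\dots,\nu^k)>0$. Let $\epsilon_\pi\in\{0,\pm1\}$ be the sign of
$\det(y(\nu^1),\dots,y(\nu^k))$, and call $\pi$ \emph{active} if
$\epsilon_\pi\ne0$. For every vertex $\nu$ of $\pi$ we have
$\|y(\nu^i)\|_\nu<2$. So all vertices of an active cell are full, and its labels
span a sublattice of $G^*$ of index at most $k!\,2^{k+N}/D\le2^{k+1}k!$.

\emph{Degree.} We claim that, outside finitely many rational hyperplanes of $U^*$,
\begin{equation}\label{eq:degree}
[\R_{\ge0}^k]=\sum_{\pi}\epsilon_\pi\,[\fc(y(\nu^1),\dots,y(\nu^k))].
\end{equation}
For small $\varepsilon>0$, the form $\phi(y)=\sum_j\varepsilon^jy_j$ is positive
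on all labels. Both sides of \eqref{eq:degree} are invariant under positive
scaling and vanish where $\phi<0$, so we may work in $H=\{\phi=1\}$. Orient
$\Delta$ and $H$ by the determinant.

Let $F\colon\Delta\to H$ be affine on each cell, with
$F(\nu)=y(\nu)/\phi(y(\nu))$ for $\nu\in\CT$. Let $F_0$ be the affine bijection
$\Delta\to H\cap\R^k_{\ge0}$ with $F_0(Ne_j)=e_j/\phi(e_j)$. By
\eqref{eq:sperner}, both maps send the facet $\nu_j=0$ into the hyperplane
$y_j=0$. Let $y\in H$ have no zero coordinate. The linear homotopy from $F_0$ to
$F$ avoids $y$ on $\partial\Delta$, so the two maps have the same degree at~$y$.
For $F_0$ this degree is the left side of \eqref{eq:degree}. If $y$ lies in no
proper subspace spanned by labels, the degree of $F$ is the right side. This
proves the claim.

\emph{Unimodular cones.} In the basis given by the labels of an active cell,
$G^*$ is a lattice containing $\Z^k$ with index at most $2^{k+1}k!$. There are
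finitely many such lattices. For each of them, fix a subdivision of the orthant
into unimodular cones; one is obtained by stellar subdivisions
\cite[Section~2.6]{Ful}. In this way the cone of $\pi$ is subdivided into at most
$C$ cones $\fc(\eta_1^\gamma,\dots,\eta_k^\gamma)$, each generated by a basis of
$G^*$. The $\eta_i^\gamma$ are combinations of the labels with coefficients at
most~$C$. Let $\nu^\gamma$ be a vertex of $\pi$ and $\epsilon_\gamma=\epsilon_\pi$.
Then $\|\eta_i^\gamma\|_{\nu^\gamma}\le C$.

Substitute these subdivisions in \eqref{eq:degree} and dualize. This gives
\eqref{eq:decomp}, with $(u_i^\gamma)$ the basis dual to $(\eta_i^\gamma)$. The
matrix $(2^{-\nu_j^\gamma}\eta^\gamma_{ij})$ has entries bounded by $C$ and
determinant of absolute value $2^{-N}D\ge1/2$. Its inverse transpose is
$(2^{\nu_j^\gamma}u^\gamma_{ij})$, so $|u_i^\gamma|_{\nu^\gamma}\le C$.
\end{proof}

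\begin{example}
Let $G^*=\{y\in\Z^2:y_2\equiv2y_1\bmod5\}$, so that $D=5$ and $N=3$. The points
$(3,0)$, $(2,1)$, $(1,2)$, $(0,3)$ admit the labels $(5,0)$, $(2,-1)$, $(1,2)$,
$(0,5)$. Formula \eqref{eq:degree} reads
\[
[\R^2_{\ge0}]=-[\fc((5,0),(2,-1))]+[\fc((2,-1),(1,2))]+[\fc((1,2),(0,5))]
\]
outside four lines. The three cones are already unimodular for $G^*$.
\end{example}

\subsection{A lower bound for families of bases}

The bases in the next lemma need not generate the lattice.

\begin{lemma}\label{lem:key}
Let $(u_1^\gamma,\dots,u_k^\gamma)$, $\gamma\in\Gamma$, be a finite family of
bases of $U$ made of vectors of~$G$. Suppose that for almost all
$\ell\in\R^k_{>0}$,
\begin{equation}\label{eq:dominate}
\frac{D}{\ell_1\cdots\ell_k}\le\sum_{\gamma\in\Gamma}\prod_{i=1}^k
\frac1{|\la\ell,u_i^\gamma\ra|}.
\end{equation}
Then there are points $\tau^\gamma\in\R^k$ such that, for all $\nu\in\CT$,
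\begin{gather}
\max_i|u_i^\gamma|_\nu\ge k^{-1}\,2^{\|\nu-\tau^\gamma\|/k},\label{eq:center}\\
\sum_{\gamma\in\Gamma}2^{-\|\nu-\tau^\gamma\|/(2k^2)}\ge
c\,(1+\lambda(\nu))^{-1/2}.\label{eq:key}
\end{gather}
Moreover, for $K\ge1$, at most $C\sqrt K\,|\Gamma|$ points $\nu\in\CT$ satisfy
$\lambda(\nu)\le K$. In particular, $|\Gamma|\ge c\,\omega(\fa)$.
\end{lemma}

\begin{proof}
Fix $\gamma$ and put $m_j=\max_i|u^\gamma_{ij}|$. Then
$k!\prod_jm_j\ge|\det(u^\gamma_{ij})|\ge1/D$. Define
$\tau^\gamma_j=b-\log_2m_j$, where $b$ is chosen so that $\sum_j\tau_j^\gamma=N$.
We have $2^{kb}=2^N\prod_jm_j\ge1/k!$, so $2^b\ge1/k$. The coordinates of
$\nu-\tau^\gamma$ add up to zero, so the largest one is at least
$\|\nu-\tau^\gamma\|/k$. Since
$\max_i|u_i^\gamma|_\nu=\max_j2^{b+\nu_j-\tau_j^\gamma}$, we get
\eqref{eq:center}.

Now fix $\nu$ and take $\ell_j=2^{\nu_j}z_j$ with $z\in[1,2]^k$. The left side of
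\eqref{eq:dominate} is at least $2^{-k-1}$. The function $x\mapsto x^{1/(2k)}$ is
subadditive, so for almost all $z$,
\begin{equation}\label{eq:power}
\frac12\le\sum_\gamma\prod_i|\la\ell,u_i^\gamma\ra|^{-1/(2k)}.
\end{equation}
For real $a\ne0$ and $a'$ we have
$\int_1^2|az+a'|^{-1/2}\,\mathrm dz\le3|a|^{-1/2}$. Integrating first in a
variable $z_j$ for which $2^{\nu_j}|u_j|$ is largest, we find
\[
\int_{[1,2]^k}|\la\ell,u\ra|^{-1/2}\,\mathrm dz\le3\,|u|_\nu^{-1/2}
\qquad(u\neq0).
\]
Integrate \eqref{eq:power} and apply H\"older's inequality with $k$ equal
exponents. This gives
\[
\frac16\le\sum_\gamma\prod_i|u_i^\gamma|_\nu^{-1/(2k)}.
\]
By \eqref{eq:center} for the largest factor and \eqref{eq:transfer} for the others,
\[
\prod_i|u_i^\gamma|_\nu\ge\bigl(k(1+\lambda(\nu))\bigr)^{-k}\,
2^{\|\nu-\tau^\gamma\|/k}.
\]
This proves \eqref{eq:key}. Finally,
$\sum_{\nu\in\Z^k}2^{-\|\nu-\tau\|/(2k^2)}\le C$ for every $\tau\in\R^k$. The
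last assertions follow by summing \eqref{eq:key} over the $\nu$ with
$\lambda(\nu)\le K$.
\end{proof}

We apply the lemma to our own decomposition.

\begin{proposition}\label{prop:near}
\textup{(a)} For $K\ge1$, at most $C\sqrt K\,\omega(\fa)$ points $\nu\in\CT$
satisfy $\lambda(\nu)\le K$.

\textup{(b)} Every $\nu\in\CT$ is within distance $C\log_2(2+\lambda(\nu))$ of a
full point.
\end{proposition}

\begin{proof}
The integral valuation, applied to \eqref{eq:decomp} at $\xi=-\ell$, gives
\[
\frac D{\ell_1\cdots\ell_k}=\sum_\gamma\frac{\epsilon_\gamma}
{\prod_i\la\ell,u_i^\gamma\ra}.
\]
So Lemma~\ref{lem:key} applies, and (a) follows. By \eqref{eq:center} and the
bound $|u_i^\gamma|_{\nu^\gamma}\le C$, we have
$\|\nu^\gamma-\tau^\gamma\|\le C$. Let $\delta$ be the distance from $\nu$ to
$\CF$. Then \eqref{eq:key} yields
\[
c\,(1+\lambda(\nu))^{-1/2}\le\sum_{\nu'\in\CF}2^{-\|\nu-\nu'\|/(2k^2)}
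\le C\,2^{-\delta/(4k^2)},
\]
which is (b).
\end{proof}

\subsection{Complexity of the decomposition}

\begin{theorem}[Efficient construction of a shortest decomposition]\label{th:construct}
Given a basis of $G$ and the generators of $\fa$, a decomposition
\eqref{eq:decomp} with at most $C\omega(\fa)$ terms can be computed in time
$C\omega(\fa)\,|I|^{O(1)}$.
\end{theorem}

\begin{proof}
We must find the full points without scanning all of $\CT$. Apply LLL reduction
to $G^*$ in the coordinates $2^{-\nu_j}y_j$, and let $\tilde\lambda(\nu)$ be the
largest $\|\cdot\|_\nu$-norm of a vector of the reduced basis. This takes
polynomial time, and $\lambda(\nu)\le\tilde\lambda(\nu)\le2^k\lambda(\nu)$ by
\cite[(1.12)]{LLL}.

A \emph{block of level $m$} is a nonempty set of points of $\CT$ with prescribed
values of $\lfloor\nu_j/2^m\rfloor$ for $j<k$. Its diameter is at most $k2^m$.
Its \emph{base point} is its element with $\nu_1,\dots,\nu_{k-1}$ divisible
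by~$2^m$. Start at the least level with $2^m>N$, where $\CT$ is a single block.
Keep a block if its base point satisfies
\[
\tilde\lambda(\nu)\le2^{k+1+k2^m}.
\]
Split each kept block into its at most $2^{k-1}$ blocks of level $m-1$, and
repeat down to level~$0$.

By \eqref{eq:trivial}, a block which contains a full point is always kept. By
Proposition~\ref{prop:near}(b), the base point of a kept block is within distance
$C2^m$ of $\CF$. So at most $C\omega(\fa)$ blocks are kept at each of the
$O(\log 2N)$ levels. We end with a set $\CF'\supseteq\CF$ of size at most
$C\omega(\fa)$.

List the cells whose lexicographically first vertex is in $\CF'$. They include
all active cells. Compute the labels of their vertices by Lenstra's
algorithm~\cite{Len}, in time $C|I|^{O(1)}$ each. The algorithm is deterministic,
so a point receives the same label in all cells. The remaining steps of
Proposition~\ref{prop:decomp} take time $C|I|^{O(1)}$ per cell.
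\end{proof}

\subsection{Typical cones}

The bound \eqref{eq:trivial} is attained, up to a constant, by most cones of
prime index.

\begin{proposition}\label{prop:typical}
Let $k\ge2$ and $0<\varepsilon<1$, and let $p$ be a sufficiently large prime. For
all but a fraction $\varepsilon$ of the vectors $a\in\{1,\dots,p-1\}^k$, the
orthant $\fa$, with the lattice $G=\Z^k+\Z\,a/p$, satisfies
$\omega(\fa)\ge c'(\log p)^{k-1}$. Here $c'>0$ depends only on $k$
and~$\varepsilon$.
\end{proposition}

\begin{proof}
The unit vectors are primitive in $G$, the index is $p$, and
$G^*=\{y\in\Z^k:\la y,a\ra\equiv0\bmod p\}$. Put $\delta=\varepsilon/24$, and let
$\CT'$ be the set of $\nu\in\CT$ with $2^{\nu_j}\ge1/\delta$ for all $j$. For
large $p$ we have $|\CT'|\ge cN^{k-1}$.

For $\nu\in\CT'$, the box $\|y\|_\nu<\delta$ contains at most
$(3\delta)^k2^N\le6\delta p$ integer points. Their coordinates are less than $p$
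in absolute value, so each nonzero one lies in $G^*$ with probability at most
$1/(p-1)\le2/p$. Thus the box contains a nonzero point of $G^*$ with probability
at most $\varepsilon/2$. By Markov's inequality, with probability at least
$1-\varepsilon$, the first minimum of $G^*$ is at least $\delta$ for at least
half of the $\nu\in\CT'$. By Minkowski's second theorem, the product of the
successive minima is at most $2^{-N}D<1$. So $\lambda(\nu)\le\delta^{1-k}$ for
these~$\nu$, and Proposition~\ref{prop:near}(a) completes the proof.
\end{proof}

\section{Shortest formulas for the intermediate generating function}

We return to the notations of Section~\ref{sub:BV}. Each cone
$\fa_\sigma\subset V_\sigma$ is taken with the lattice $\Lambda_\sigma$, and its
index is denoted by $D_\sigma$. Put
\[
\omega(\fc,L)=\sum_{\sigma\in\CB}\omega(\fa_\sigma),\qquad
D(\fc,L)=\max_{\sigma\in\CB}D_\sigma .
\]
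These numbers do not depend on the signs $\epsilon_{\sigma,j}$.

\subsection{Computation of a short formula}

\begin{theorem}[Short formula for $S^L(s+\fc)(\xi)$]\label{th:short}
There is an algorithm which, given
\begin{inputlist}
\item the generators $w_1,\dots,w_d\in\Z^d$ of a simplicial cone $\fc$,
\item a rational basis of a subspace $L\subset\R^d$ of codimension $k$,
\end{inputlist}
computes in time $C\omega(\fc,L)\,|I|^{O(1)}$
\begin{outputlist}
\item a set $\Gamma$ with $|\Gamma|\le C\omega(\fc,L)$,
\item for each $\gamma\in\Gamma$, a number $\alpha_\gamma\in\Q$ and a rational
basis $u_1^\gamma,\dots,u_d^\gamma$ of $V$, of size $C|I|^{O(1)}$,
\end{outputlist}
with the following properties. For $i\le k$, the vector $u_i^\gamma$ lies in
$\Lambda+L$ and the element $\eta_i^\gamma$ of the dual basis is integral. For
$i>k$, the vector $u_i^\gamma$ lies in~$L$. For every $s\in\R^d$,
\begin{equation}\label{eq:short}
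S^L(s+\fc)(\xi)=\e^{\la\xi,s\ra}\sum_{\gamma\in\Gamma}\alpha_\gamma
\prod_{i=1}^k\frac{\e^{\{-\la\eta_i^\gamma,s\ra\}\la\xi,u_i^\gamma\ra}}
{1-\e^{\la\xi,u_i^\gamma\ra}}\prod_{i=k+1}^d\frac1{\la\xi,u_i^\gamma\ra}.
\end{equation}
\end{theorem}

\begin{proof}
Enumerate $\CB$ by deciding, for $j=1,\dots,d$ in turn, whether $j\in\sigma$. A
rank computation detects the branches which contain no basis, so this takes
polynomial time per element of $\CB$. For each $\sigma$, compute the signs
$\epsilon_{\sigma,j}$ and a basis of $\Lambda_\sigma$, and apply
Theorem~\ref{th:construct} to $\fa_\sigma$. Complete each resulting basis
$u_1^\gamma,\dots,u_k^\gamma$ of $\Lambda_\sigma$ by the vectors
$\rho_\sigma(w_j)$, $j\notin\sigma$. For $i\le k$, the form $\eta_i^\gamma$
vanishes on $L$ and is integral on $\Lambda_\sigma$, hence on $\Lambda$. Now
\eqref{eq:short} follows from \eqref{eq:BV}, \eqref{eq:decomp} and
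\eqref{eq:unimodular}.
\end{proof}

\subsection{No formula is shorter}

The lower bound holds for a much wider class of expressions than
\eqref{eq:short}. They need only be valid for one vertex $s$, and they need not
come from a decomposition of the cone.

\begin{definition}
A \emph{formula of length $n$} for $S^L(s+\fc)$ is an identity of meromorphic
functions
\begin{equation}\label{eq:formula}
S^L(s+\fc)(\xi)=\sum_{\gamma=1}^nR_\gamma(\xi)\,
\frac{\e^{\la\xi,a_\gamma\ra}}
{\prod_{i=1}^{k_\gamma}\bigl(1-\e^{\la\xi,u_i^\gamma\ra}\bigr)},
\end{equation}
where $R_\gamma$ is any rational function with complex coefficients,
$a_\gamma\in V$, $0\le k_\gamma\le k$, and
$u_i^\gamma\in(\Lambda+L)\setminus\{0\}$.
\end{definition}

This includes the formulas of \cite{BBKV} and, for $L=\{0\}$, those
of~\cite{Bar94,XZ}.

\begin{theorem}[Lower bound]\label{th:lower}
For every rational simplicial cone $\fc$, every rational subspace $L$ of
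codimension $k$, and every $s\in V$, any formula for $S^L(s+\fc)$ has length at
least $c\,\omega(\fc,L)$.
\end{theorem}

\begin{proof}
Consider a formula \eqref{eq:formula}. Let
$A_\gamma=a_\gamma+\operatorname{span}(u_1^\gamma,\dots,u_{k_\gamma}^\gamma)$,
and for $\sigma\in\CB$ let $\Gamma_\sigma=\{\gamma:A_\gamma=s+V_\sigma\}$. The
spaces $V_\sigma$ are distinct, so the sets $\Gamma_\sigma$ are disjoint. For
$\gamma\in\Gamma_\sigma$, the vectors $u_i^\gamma$ form a basis of $V_\sigma$ and
lie in $\Lambda_\sigma$. By Lemma~\ref{lem:key}, it suffices to show that these
bases satisfy \eqref{eq:dominate} for the cone $\fa_\sigma$.

We expand both sides in a generic direction, in the manner of
Lawrence~\cite{Law}. The $\sigma'$-term of \eqref{eq:BV} is $R_{\sigma'}$ times
the generating function of the set
\[
X_{\sigma'}=(s+\fa_{\sigma'})\cap(\rho_{\sigma'}(s)+\Lambda_{\sigma'}).
\]
That function is a finite sum of exponentials $\e^{\la\xi,x\ra}$ with
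$x\in s+V_{\sigma'}$, divided by $\prod_v(1-\e^{\la\xi,v\ra})$, where $v$ runs
over the primitive generators of $\fa_{\sigma'}$. Let $E$ be the finite set
consisting of all these $v$ and all the $u_i^\gamma$.

Fix $\sigma$. Let $\ell\in V_\sigma^*$ take positive values
$\ell_1,\dots,\ell_k$ on the primitive generators of $\fa_\sigma$, and assume
that it vanishes on no vector of $E\cap V_\sigma$. This excludes finitely many
hyperplanes. Extend $\ell$ to a linear form on $V$ which vanishes on no vector
of~$E$.

The exponentials $\e^{\la\xi,x\ra}$, $x\in V$, are linearly independent over the
field $\mathbb K$ of rational functions of~$\xi$. So, after clearing the
denominators $1-\e^{\la\xi,u\ra}$, the equality of the right sides of
\eqref{eq:BV} and \eqref{eq:formula} is an identity in the group algebra
$\mathbb K[V]$. Embed this algebra in the ring of formal series
$\sum_xq_xz^x$, $q_x\in\mathbb K$, which for each $r$ have finitely many nonzero
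terms with $\la\ell,x\ra\le r$. For $u\in E$, the element $1-z^u$ is invertible
in this ring. Its inverse is $\sum_{m\ge0}z^{mu}$ if $\la\ell,u\ra>0$, and
$-\sum_{m\ge1}z^{-mu}$ otherwise. Therefore \eqref{eq:BV} and \eqref{eq:formula}
have the same expansion.

The $\sigma$-term of \eqref{eq:BV} expands to $R_\sigma\sum_{x\in X_\sigma}z^x$,
with $R_\sigma\ne0$. A term $\sigma'\ne\sigma$ is supported in $s+V_{\sigma'}$,
and a term $\gamma\notin\Gamma_\sigma$ is supported in $A_\gamma$. These affine
spaces have dimension at most $k$ and differ from $s+V_\sigma$, so they meet it
in dimension less than~$k$. Every point of $X_\sigma$ outside these finitely many
spaces must lie in the support of a term $\gamma\in\Gamma_\sigma$.

Count the points with $\la\ell,x\ra\le r$ as $r\to\infty$. The set $X_\sigma$ has
$(1+o(1))\,D_\sigma r^k/(k!\,\ell_1\cdots\ell_k)$ of them, of which $o(r^k)$ lie
in the exceptional spaces. The support of a term $\gamma\in\Gamma_\sigma$ has at
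most $(1+o(1))\,r^k/(k!\prod_i|\la\ell,u_i^\gamma\ra|)$ of them. Comparing
leading terms gives \eqref{eq:dominate}.
\end{proof}

\begin{corollary}[Worst-case length]\label{cor:worst}
Formula \eqref{eq:short} has at most
\[
C\binom dk\bigl(1+\log_2D(\fc,L)\bigr)^{k-1}
\]
terms. Conversely, for all $d\ge k\ge2$ and all primes $p\geq C$, there is a pair
$(\fc,L)$ with $D(\fc,L)=p$ such that, for every $s$, every formula for
$S^L(s+\fc)$ has at least $c\,d^k(\log p)^{k-1}$ terms.
\end{corollary}

\begin{proof}
The upper bound follows from \eqref{eq:trivial}. For the converse, take a cone
$\fc(v_1,\dots,v_k)\subset\R^k$ given by Proposition~\ref{prop:typical} with
$\varepsilon=1/2$, written in a basis of its lattice. In $\R^k\times\R^{d-k}$,
let $L=\{0\}\times\R^{d-k}$. Put $w_j=(v_j,0)$ for $j\le k$, and
$w_{k+m}=(v_{j(m)},e_m)$ with $j(m)\equiv m\bmod k$. Then
$|\CB|\ge\lfloor d/k\rfloor^k$, and each $\sigma\in\CB$ projects to the basis
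$v_1,\dots,v_k$. Apply Theorem~\ref{th:lower}.
\end{proof}

\section{Computation of intermediate Ehrhart quasi-polynomials}

For a simple full-dimensional polytope $\fp$ with vertex set $\CV$, put
$\omega(\fp,L)=\sum_{s\in\CV}\omega(\fc_s,L)$. If $D$ is the largest of the
numbers $D(\fc_s,L)$, then
\begin{equation}\label{eq:omegap}
\omega(\fp,L)\le C\,|\CV|\binom dk(1+\log_2D)^{k-1}.
\end{equation}

\begin{theorem}\label{th:ehrhart}
There is an algorithm which, given
\begin{inputlist}
\item the vertices of a simple full-dimensional rational polytope
$\fp\subset\R^d$,
\item a rational basis of a subspace $L$ of codimension $k$,
\item a vector $\ell\in\Q^d$, and a number $M\in\N$ in unary encoding,
\end{inputlist}
computes in time $C\omega(\fp,L)\,|I|^{O(1)}\le C|I|^{O(k)}$
\begin{outputlist}
\item a set $\Gamma$ with $|\Gamma|\le C\omega(\fp,L)$,
\item for $\gamma\in\Gamma$ and $1\le i\le k$, rational numbers
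$\zeta_i^\gamma$, $x_i^\gamma$, $y_i^\gamma$,
\item for $\gamma\in\Gamma$ and $0\le m\le d+M$, polynomials
$f^{\gamma,m}\in\Q[X,Y]$,
\end{outputlist}
such that $S^L(t\fp,\la\ell,x\ra^M)=\sum_{m=0}^{d+M}E_m(t)\,t^m$ for all real
$t>0$, where
\[
E_m(t)=\sum_{\gamma\in\Gamma}f^{\gamma,m}\Bigl(\sum_{i=1}^kx_i^\gamma
\{\zeta_i^\gamma t\},\ \sum_{i=1}^ky_i^\gamma\{\zeta_i^\gamma t\}\Bigr).
\]
If a rational $t>0$ is added to the input, the value of the sum is computed
within the same time bound.
\end{theorem}

\begin{proof}
Find the edges of $\fp$ by linear programming. Apply Theorem~\ref{th:short} to
each cone $\fc_s$, and insert the results in \eqref{eq:brion}. Let $\Gamma$ index
all the terms. Scale each $u_i^\gamma$ to an integer vector, and let $b$ be an
integer which exceeds the absolute values of all their coordinates by at
least~$2$. Then $\ell'=(1,b,\dots,b^{d-1})$ is orthogonal to none of the
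$u_i^\gamma$, and it has size $C|I|^{O(1)}$.

Put $\xi=z(\ell+\varepsilon\ell')$. The coefficient of $z^M$ in
$S^L(t\fp)(\xi)$ is a polynomial in $\varepsilon$ with constant term
$S^L(t\fp,\la\ell,x\ra^M)/M!$. Consider a term $\gamma$ belonging to the
vertex~$s$, and drop the index~$\gamma$. Put
\[
\zeta_i=-\la\eta_i,s\ra,\qquad x_i=\la\ell,u_i\ra,\qquad
y_i=\la\ell',u_i\ra,\qquad \beta_i=x_i+\varepsilon y_i,
\]
and $X=\sum_{i\le k}x_i\{\zeta_it\}$, $Y=\sum_{i\le k}y_i\{\zeta_it\}$. The term
equals
\[
\alpha\,z^{-d}\,\e^{z(X'+\varepsilon Y')}\prod_{i=1}^k
\frac{z\beta_i}{1-\e^{z\beta_i}}\prod_{i=1}^d\frac1{\beta_i},
\qquad\text{where}\quad
\begin{aligned}X'&=X+t\la\ell,s\ra,\\ Y'&=Y+t\la\ell',s\ra.\end{aligned}
\]
The last product has a pole of order at most $d$ at $\varepsilon=0$. The
coefficient of $z^M\varepsilon^0$ in the term is a polynomial $F(X',Y')$ of
degree at most $d+M$. It is obtained by multiplying $O(d)$ series, truncated at
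degree $d+M$ in $z$ and at relative degree $d$ in $\varepsilon$. Their
coefficients have polynomial size, so this takes time $C|I|^{O(1)}$. We let
$f^{\gamma,m}$ be the coefficient of $t^m$ in
$M!\,F(X+t\la\ell,s\ra,\,Y+t\la\ell',s\ra)$.

For rational $t$, each term has a value of size $C|I|^{O(1)}$. Adding the values
along a balanced binary tree, with fast integer arithmetic, takes time
quasi-linear in their total size. Finally, $\log D\le|I|^{O(1)}$, so
\eqref{eq:omegap} gives $\omega(\fp,L)\le C|I|^{O(k)}$.
\end{proof}

\begin{remark}
Expanding each $f^{\gamma,m}$ in the $k$ variables $\{\zeta_i^\gamma t\}$ gives
step polynomials of the form used in \cite[Section~4]{BBKV}. The running time
remains $C|I|^{O(k)}$.
\end{remark}

\begin{corollary}[Counting lattice points]\label{cor:count}
The number of integer points of a rational polytope in $\R^k$, given by
inequalities, can be computed in time $C|I|^{O(k)}$. For a full-dimensional
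simplex, the time is $C|I|^{k+O(1)}$.
\end{corollary}

\begin{proof}
Use Theorem~\ref{th:ehrhart} with $d=k$, $L=\{0\}$, $M=0$ and $t=1$. For a
simplex, $\log D\le C|I|$, and \eqref{eq:omegap} gives the bound. A nonempty
polytope given by $m$ inequalities $\la a_i,x\ra\le b_i$ with integer data has
the same integer points as its perturbation
$\la a_i,x\ra\le b_i+\varepsilon^i$. For a small $\varepsilon>0$ of polynomial
size, the latter is simple and full-dimensional. Its vertices have polynomial
size and are found by inspecting $\binom mk$ bases.
\end{proof}

\section{Hardness when the codimension varies}

Theorem~\ref{th:lower} does not rule out a fast method which avoids generating
functions. We now exclude this under standard hypotheses. We use the Exponential
Time Hypothesis (ETH) in the following form~\cite{IPZ}: for some $\delta_0>0$,
no algorithm decides $3$-SAT formulas with $m$ clauses in time
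$O(2^{\delta_0m})$.

\begin{theorem}\label{th:hard}
Counting the integer points of a rational simplex is $\#\mathrm W[1]$-hard under
parameterized Turing reductions, the parameter being the dimension. Under ETH,
there is $\delta>0$ such that, for every sufficiently large $k$, no algorithm
solves this problem in dimension $k$ in time $C|I|^{\delta k}$.
\end{theorem}

The count is the value $S^{\{0\}}(\fp,1)$. So under ETH, the exponent $O(k)$ in
Theorem~\ref{th:ehrhart} and Corollary~\ref{cor:count} is optimal.

\subsection{Storing a list in a continued fraction}

\begin{lemma}\label{lem:cf}
Given integers $q\ge2$ and $b_1,\dots,b_n$, one can compute in polynomial time a
fraction $\alpha=P/Q$, with $\log Q=O(n\log q)$, which has the following
property. For $g=(x,y)\in\Z^2$, put
\[
\psi(g)=\bigl(q^2\,x\,(x\alpha-y)\bigr)^{-2}\ \text{ if }x(x\alpha-y)\ne0,
\qquad\psi(g)=0\ \text{ otherwise}.
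\]
There are pairwise non-proportional primitive vectors $g_1,\dots,g_n\in\Z^2$
such that
\begin{enumerate}[\rm(a)]
\item $g_j\equiv(1,b_j)\bmod q$ and $1\le\psi(g_j)\le(1+2q^{-2})^2$;
\item the sum of $\psi(g)$ over all $g\notin\bigcup_j\Z g_j$ is $O(n/q^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b_0=0$ and let $\alpha=[0;a_1,\dots,a_{2n+1}]$, where
\[
a_1=q,\qquad a_{2j+1}=q^2,\qquad a_{2j}\equiv b_j-b_{j-1}\bmod q,\quad
1\le a_{2j}\le q
\]
for $1\le j\le n$. The convergents $y_m/x_m$ correspond to primitive vectors
$h_m=(x_m,y_m)$, with $h_{-1}=(0,1)$, $h_0=(1,0)$ and $h_m=a_mh_{m-1}+h_{m-2}$.
By induction, $h_{2j+1}\equiv(0,1)$ and $h_{2j}\equiv(1,b_j)$ modulo~$q$. For
$0\le m\le2n$ we have the classical estimate
\[
a_{m+1}\le|x_m(x_m\alpha-y_m)|^{-1}\le a_{m+1}+2 .
\]
So $g_j=h_{2j}$ satisfies (a). The last convergent has $\psi=0$, and the $n+1$
remaining ones have $\psi\le(q+2)^2/q^4$.

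Since $\psi(mg)=m^{-4}\psi(g)$, it suffices to prove (b) for primitive $g$ with
$x>0$. If $g$ is not a convergent, then $|x(x\alpha-y)|\ge1/2$ by Legendre's
theorem. Let $T\ge1$, and count the primitive $g$ with $x>0$ and
$0<|x(x\alpha-y)|\le T$. They satisfy $x\le TQ$. For $2^e\le x<2^{e+1}$, the
fractions $y/x$ lie within $T4^{-e}$ of $\alpha$ and are at least $4^{-e-1}$
apart. Hence there are at most $(8T+1)(1+\log_2TQ)$ such vectors in all. Summing
over $T=1,2,4,\dots$, we see that the non-convergents contribute
$O(q^{-4}\log Q)=O(n/q^2)$.
\end{proof}

\subsection{From zero sums to lattice points}

An instance of \emph{$r$-SUM} consists of $r$ nonempty lists $(b_{i,j})_j$,
$1\le i\le r$, each with at most $n$ integers, of absolute value at most
$B\ge1$. A \emph{solution} is a tuple $(j_1,\dots,j_r)$ with
$\sum_ib_{i,j_i}=0$. Let $W$ be the number of solutions.

\begin{proposition}\label{prop:reduction}
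There is a computable function $f$ such that $W$ can be computed in time
$f(r)(n\log2B)^{O(1)}$, given an oracle which counts the integer points of
rational simplices of dimension at most~$6r$.
\end{proposition}

\begin{proof}
Let $K\ge1$ be an integer to be chosen, and put $q=2rBK+1$. Apply
Lemma~\ref{lem:cf} to each list, obtaining $P_i/Q_i$, $\psi_i$ and $g_{i,j}$.
Define
\[
\CM=\Bigl\{\bigl((x_i,y_i)\bigr)_{i\le r}\in\Z^{2r}:\ x_1\equiv\dots\equiv x_r,
\ \ \sum_iy_i\equiv0\pmod q\Bigr\}
\]
and $Z=\sum_{\CM}\prod_i\psi_i(x_i,y_i)$.

\emph{The number $Z$ determines $W$.} Call a vector \emph{good} for the list $i$
if it equals $mg_{i,j}$ with $1\le|m|\le K$. By the lemma, the sum of $\psi_i$
over $\Z^2$ is $O(n)$. Its sum over the vectors which are not good is
$O(n/q^2+n/K^3)=O(n/K^2)$. So the tuples having a component which is not good
contribute at most $O(n)^r/K^2$ to~$Z$.

A tuple $(m_ig_{i,j_i})_i$ of good vectors lies in $\CM$ exactly when the $m_i$
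are congruent and $\sum_im_ib_{i,j_i}\equiv0$ modulo~$q$. As $q>2rBK$, this means
that all $m_i$ are equal and that $(j_1,\dots,j_r)$ is a solution. Each solution
therefore contributes
\[
2\sum_{m=1}^Km^{-4r}\prod_i\psi_i(g_{i,j_i})=2\zeta(4r)+O(K^{-2}),
\]
where $\zeta$ is Riemann's function. Since $W\le n^r$, there is an absolute
integer $C_1\ge2$ such that $|Z-2\zeta(4r)W|\le(C_1n)^r/K^2$. We choose
$K=(C_1n)^r$. Then $W$ is the integer nearest to $Z/(2\zeta(4r))$, and
$\log Q_i=O(rn\log2nB)$.

\emph{The number $Z$ comes from a Dedekind sum} (compare~\cite{Zag}). Let
$\CM'\subseteq\Z^{2r}$ be the image of $\CM$ under the maps
$(x_i,y_i)\mapsto(x_i,P_ix_i-Q_iy_i)$, and let $D=q^r\prod_iQ_i$ be its index.
Then
\[
Z=q^{-4r}\prod_iQ_i^2\cdot Z',\qquad
Z'=\sum_{m\in\CM',\ m_1\cdots m_{2r}\ne0}(m_1\cdots m_{2r})^{-2}.
\]
On $[0,1]$, the polynomial $B_2(x)=x^2-x+\frac16$ is the sum of the absolutely
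convergent series $\sum_{m\ne0}\e^{2\pi\mathrm imx}/(2\pi^2m^2)$. Let
$\CM''=D\,(\CM')^*\subseteq\Z^{2r}$. Orthogonality of the characters of
$(\CM')^*/\Z^{2r}$ gives
\begin{equation}\label{eq:dedekind}
\sum_{u\in\CM''\cap[0,D)^{2r}}\ \prod_{j=1}^{2r}B_2(u_j/D)
=D\,(2\pi^2)^{-2r}\,Z'.
\end{equation}
The number $\zeta(4r)/\pi^{4r}$ is rational. Thus $Z/(2\zeta(4r))$ is an explicit
rational multiple of the left side of \eqref{eq:dedekind}.

\emph{The Dedekind sum is computed by counting.} We have
$6D^2B_2(u/D)=D^2-6u(D-u)$. So it suffices to compute, for each
$J\subseteq\{1,\dots,2r\}$, the sum of $\prod_{j\in J}u_j(D-u_j)$ over the same
points~$u$. This sum is the number of points $(u,y,z)$ of the lattice
$\CM''\times\Z^J\times\Z^J$ in the polytope
\[
0\le u_j\le D-1\ \ (1\le j\le 2r),\qquad
0\le y_j\le u_j-1,\ \ u_j\le z_j\le D-1\ \ (j\in J).
\]
The polytope has dimension at most $6r$ and is given by at most $12r$
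inequalities. Triangulate it using only its vertices. By inclusion--exclusion,
its count is an integer combination of the counts of the faces of the
triangulation, whose number is bounded in terms of~$r$. For each face, a Hermite
normal form computation either shows that its affine hull has no lattice point,
or gives lattice coordinates on that hull. In these coordinates the face is an
input for the oracle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hard}]
It remains to use the known hardness of $r$-SUM~\cite{ALW,PW}. We recall the
reductions in the form needed here.

Counting the $\kappa$-cliques of a graph is $\#$W[1]-complete~\cite{FG}. Let the
vertices be $0,\dots,v-1$, and assume that there is an edge. To the ordered pairs
$(a,b)$ of distinct elements of $\{1,\dots,\kappa\}$, assign distinct powers
$\beta_{ab}$ of $v$, with exponents less than $\kappa^2$. For each $a$, form the
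list of the numbers $x\sum_{b\ne a}\beta_{ab}$, where $x$ is a vertex. For each
$a<b$, form the list of the numbers $-x\beta_{ab}-y\beta_{ba}$, where $(x,y)$ is
an ordered pair of adjacent vertices. In a sum of one entry from each list, the
coefficient of each $\beta_{ab}$ has absolute value less than~$v$. The sum is
therefore zero exactly when all these coefficients vanish, that is, when the
chosen edges join the chosen vertices. So $W$ is $\kappa!$ times the number of
$\kappa$-cliques, and $r=\kappa+\binom\kappa2$. The first assertion follows from
Proposition~\ref{prop:reduction}.

Now suppose that dimension $k\ge6$ can be treated in time $C|I|^{\delta k}$. Then
so can all smaller dimensions, because a pyramid of height $1/2$ over a simplex
has the same integer points as its base. The standard reduction turns a $3$-SAT
formula with $m$ clauses into an instance of Subset Sum with $O(m)$ numbers of
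$O(m)$ bits. Let $r=\lfloor k/6\rfloor$. Divide the numbers into $r$ groups of
nearly equal size, list the subset sums of each group, and subtract the target
from the entries of the first list. This is an instance of $r$-SUM with
$n\le2^{1+O(m/r)}$ and $\log B=O(m)$. By Proposition~\ref{prop:reduction}, the
formula is decided in time
\[
C\,(nm)^{O(1+\delta k)}\le C\,m^{C}\,2^{O(\delta+1/k)\,m}\qquad(\delta\le1).
\]
For small $\delta$ and large $k$, this contradicts ETH.
\end{proof}

\end{document}
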